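\documentclass[11pt]{amsart}
\usepackage{enumerate,amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{notation}[equation]{Notation}
\newtheorem{question}[equation]{Question}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\rep}{\mathsf{rep}}
\newcommand{\triv}[1]{\underline{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[Nonlinearizable actions]{Nonlinearizable actions on path algebras, free algebras and affine spaces}
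\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Classifications of Hopf actions on path algebras usually assume that the action preserves the path length filtration. We show that no change of generators can guarantee this. Every nontrivial finite group has a nonlinearizable action on a path algebra, and one quiver with three vertices carries families of nonconjugate involutions with arbitrarily many parameters. Linearization also fails for free associative algebras: in rank four for groups of order eight, and in rank three for the Kac--Paljutkin Hopf algebra.

We then turn to polynomial algebras and determine the complex reductive groups for which the equivariant Serre problem has a positive answer. They are exactly the abelian ones. Every other reductive group, in particular every nonabelian finite group, acts faithfully and nonlinearizably on the total space of a vector bundle over a representation.
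\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Context and motivation}
Our ground field is $\kk=\mathbb{C}$, and all quivers are finite.

An action of a Hopf algebra $H$ on a path algebra $\kk Q$ is \emph{filtered} if it preserves the ascending filtration by path length. A filtered action is determined by a finite-dimensional representation of $H$, and much is known about such actions. Kinser and Walton \cite{KW} treated Taft algebras. Kinser and Oswald \cite{KO} parametrized the filtered actions of $U_q(\mathfrak b)$, $U_q(\mathfrak{sl}_2)$, generalized Taft algebras and $u_q(\mathfrak{sl}_2)$, and Askelsen and Kinser \cite{AK} treated Hopf--Ore extensions of group algebras. Etingof, Kinser and Walton \cite{EKW} describe graded actions as tensor algebras in $\rep(H)$; see also \cite{Betz}.

Call an action \emph{linearizable} if some algebra automorphism conjugates it to a filtered action. The results above account for all actions only to the extent that actions are linearizable. One would expect this above all when $H$ is semisimple, for instance the group algebra of a finite group. For finite groups it does hold when $Q$ is acyclic, by the invariant Wedderburn theorem \cite{Taft}. It also holds for the free algebra of rank two, by the structure of its automorphism group \cite[Ch.~6]{Cohn}. For one vertex and more loops, the question is the \emph{linearization problem for free associative algebras}. A positive result for maximal tori is given in \cite{EKRYZ}. We know of no earlier counterexample for a finite group.

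The commutative version of the problem has a long history, surveyed in \cite{Kraft}. Bass and Haboush \cite{BH} tied it to the \emph{equivariant Serre problem}: for a reductive group $G$, is every algebraic $G$-vector bundle over a representation of $G$ trivial? Schwarz \cite{Schwarz} found the first nontrivial bundles and nonlinearizable actions, and Knop \cite{Knop} found them for all connected nonabelian reductive groups. For abelian $G$ all such bundles are trivial, by a theorem of Masuda, Moser-Jauslin and Petrie \cite{MMP}. For nonabelian finite groups, the counterexamples known to us cover particular families, such as dihedral groups; see \cite{MP,FM,Kraft}.

\subsection{Summary of main results}
Section \ref{sec:paths} answers the noncommutative question in the negative. The first statement combines Theorem \ref{thm:cyclic} and Corollary \ref{cor:allgroups}.

\begin{thm}
Every nontrivial finite group has a faithful nonlinearizable action on the path algebra of a connected quiver. For $\ZZ/n\ZZ$, a single quiver with $n+1$ vertices carries families of pairwise nonconjugate actions with arbitrarily many parameters.
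\end{thm}

The second statement paraphrases Theorem \ref{thm:free} and its consequences.

\begin{thm}
Each of the following has a faithful nonlinearizable action on a free associative algebra of finite rank:
\begin{enumerate}[(a)]
\item the dihedral and quaternion groups of order $8$, in rank $4$;
\item the Kac--Paljutkin Hopf algebra, in rank $3$;
\item every nonabelian finite group which is nilpotent or has odd order;
\item every semisimple Hopf algebra with a character $\chi\neq\varepsilon$ and a simple module $W$ such that $\chi\otimes W\cong W$ and $W$ does not occur in $W^*\otimes W$.
\end{enumerate}
\end{thm}

Explicit formulas are in Examples \ref{eg:involution} and \ref{eg:dihedral}. The idea is that left and right multiplication on a bimodule commute, but their equivariant versions may commute only up to a scalar. They then generate a quantum plane. This ring has nonfree projective ideals, of the kind constructed by Ojanguren--Sridharan \cite{OS} and Stafford \cite{Stafford}. The corresponding bimodules become free when the action is forgotten, so their tensor algebras are path algebras.

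Section \ref{sec:affine} settles the equivariant Serre problem for all reductive groups (Theorem \ref{thm:serre}).

\begin{thm}
Let $G$ be a reductive group, possibly finite or disconnected. All $G$-vector bundles over representations of $G$ are trivial if and only if $G$ is abelian. If $G$ is not abelian, it has a faithful nonlinearizable action on an affine space.
\end{thm}

The ``if'' direction is \cite{MMP}. Our proof of the rest uses the example of \cite{FM} for the nonlinearizability statement for $S_3$. For nonsolvable finite groups it uses a theorem from \cite{LMT} which depends on the classification of finite simple groups. We do not settle linearization for abelian groups acting on free algebras or on affine spaces.

\section{Background and preliminaries}
\subsection{Hopf actions and bimodules}
Let $A,A'$ be left $H$-module algebras. An \emph{equivariant $A$-$A'$-bimodule} is a bimodule $P$ with an $H$-module structure for which $A\otimes P\otimes A'\to P$ is $H$-linear. If $A=A'$, the tensor algebra $T_A(P)$ is an $H$-module algebra. Paths are composed from left to right, and $e_i$ denotes the idempotent at a vertex $i$.

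\subsection{Right ideals of the quantum plane}
\begin{notation}\label{not:R}
Let $q$ be a root of unity of order $n\geq2$, and put
\[
R=\kk\langle x,y\rangle/(xy-qyx).
\]
This is a noetherian domain with basis $\{x^iy^j\}$. For $0\neq f\in y\kk[y^n]$ we have $xf=qfx$, and we define the right ideal
\[
I_f=\{b\in R\mid (1-f)b\in(1-x)R\}.
\]
\end{notation}

The row $(1-x,\,1-f)$ is unimodular, because
\begin{equation}\label{eq:unimodular}
(1-f)(1-qx)-(1-x)(q-f)=1-q.
\end{equation}
Part (a) below is an instance of the degree argument in \cite{Stafford}.

\begin{lemma}\label{lem:ideals}
Let $f,f'\in y\kk[y^n]$ be nonzero.
\begin{enumerate}[(a)]
\item The right ideal $I_f$ is not principal. Hence it is not a free module.
\item Let $\theta$ be the automorphism $x\mapsto\lambda x$, $y\mapsto\mu y$ of $R$. If $\theta(I_f)\cong I_{f'}$ as right modules, then $\lambda=1$ and $f'(y)=f(\mu y)$.
\end{enumerate}
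\end{lemma}
\begin{proof}
Identify $R/(1-x)R$ with $\kk[y]$, on which $x$ acts by $u(y)\cdot x=u(q^{-1}y)$. Then $I_f$ is the annihilator of $1-f$. The elements $1$ and $f$ are eigenvectors of $x$ with distinct eigenvalues $1$ and $q^{-1}$. Hence
\begin{equation}\label{eq:elements}
I_f\cap\kk[x]=(1-x)(1-qx)\kk[x],\qquad b_f:=x(1-f)-(1-q^{-1}f)\in I_f.
\end{equation}

(a) Degrees in $x$ and in $y$ are additive on products. By the first part of \eqref{eq:elements}, a generator of $I_f$ would lie in $\kk[x]$ and have degree $2$. It could not divide $b_f$, which has degree $1$ in $x$. Finally, a free right ideal of an Ore domain is principal.

(b) Replacing $f$ by $f(\mu y)$, we may assume $\mu=1$. The isomorphism is left multiplication by an element $u$ of the quotient division ring of $R$. Let $\tilde R$ be the skew polynomial ring in $y$ over $\kk(x)$. Both ideals generate $\tilde R$ as a right ideal, so $u\tilde R=\tilde R$ and $u\in\kk(x)^\times$.

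Setting $y=0$ maps $I_f$ into $(1-x)\kk[x]$ by definition, and onto it because $b_f\mapsto x-1$. So $u$ is a scalar multiple of $(1-x)/(1-\lambda x)$. Intersecting $u\,\theta(I_f)=I_{f'}$ with $\kk(x)$ now gives $(1-q\lambda x)\kk[x]=(1-qx)\kk[x]$. Thus $\lambda=1$ and $I_f=I_{f'}$. In particular $b_f$ annihilates $1-f'$, that is,
\[
(1-q^{-1}f')(1-f)=(1-f')(1-q^{-1}f).
\]
This simplifies to $(1-q^{-1})(f'-f)=0$.
\end{proof}

\subsection{Two results on finite groups}\label{sec:groups}
A nonabelian finite group has a \emph{minimal nonabelian quotient}, meaning a nonabelian quotient all of whose proper quotients are abelian. By \cite[Lemma~12.3]{Isaacs}, if such a quotient $G$ is solvable, then one of the following holds:
\begin{enumerate}[(i)]
\item $G/Z(G)$ is abelian;
\item $G=N\rtimes D$, where $N$ is an elementary abelian $p$-group and $D\neq1$ is an abelian group acting faithfully and irreducibly on $N$.
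\end{enumerate}

\begin{notation}\label{not:groups}
In case (i), let $W$ be a simple module of dimension greater than $1$. The operators of $G$ on $W$ span $\End(W)$ and commute up to scalars. So each of them spans a one-dimensional submodule of $\End(W)$, and $\End(W)$ is a sum of characters. Choose two of them, $\sigma$ and $\sigma'$, with $\sigma\sigma'=q\sigma'\sigma$ and $q\neq1$. Determinants show that $q$ is a root of unity. Let $s,t$ be the coordinates on the module $\kk\sigma\oplus\kk\sigma'$. This notation makes sense for any nonabelian reductive group with $G/Z(G)$ abelian.

In case (ii), Schur's lemma identifies the character group of $N$ with the additive group of a finite field $\FF$, so that $D\subset\FF^\times$ and $\FF=\FF_p[D]$. Let $W$ be the simple module with basis $\{w_c\}_{c\in D}$, where $w_c$ has $N$-weight $c$ and $D$ permutes the basis regularly. For $d\in D\setminus\{1\}$, let $V_d\subset\End(W)$ be the span of the matrix units $w_c\mapsto w_{dc}$. Their weights $(d-1)c$ are distinct and are permuted transitively, so $V_d$ is a simple submodule. The corresponding coordinates $z_c\in V_d^*$ have weights $(1-d)c$.
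\end{notation}

\begin{theorem}[Le--Moori--Tong-Viet \cite{LMT}]\label{thm:LMT}
Let $G$ be a finite group. Suppose every irreducible character of degree greater than $1$ has a multiple which is induced from an irreducible character of a proper subgroup. Then $G$ is solvable.
\end{theorem}

If a multiple of an irreducible character is induced from some character of a subgroup, then each irreducible constituent of the latter also induces such a multiple.

\section{Actions which cannot be filtered}\label{sec:paths}
\subsection{A freeness lemma}
The next lemma shows that the bimodules constructed below are free once the action is forgotten.

\begin{lemma}\label{lem:free}
Let $L$ be a module over a $\kk$-algebra, with module endomorphisms $s,\sigma,z$ such that:
\begin{enumerate}[(i)]
\item $s$ commutes with $\sigma$ and $z$, and $L$ is torsion-free over $\kk[s]$;
\item $\sigma$ is invertible and diagonalizable, with finitely many eigenvalues;
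\item $\sigma z=qz\sigma$ for some $q\neq0,1$.
\end{enumerate}
Put $x=s\sigma$. Then $P=\{b\in L\mid(1-z)b\in(1-x)L\}$ is isomorphic to $L$.
\end{lemma}
\begin{proof}
Let $p_\lambda$ be the eigenprojections of $\sigma$. An element $c$ lies in $(1-x)L$ if and only if $p_\lambda c\in(1-\lambda s)L$ for all $\lambda$. Choose $\ell_\lambda\in\kk[s]$ with $\ell_\lambda(\mu^{-1})=\delta_{\lambda,\mu}$ for all eigenvalues $\mu$, and form the product, in any order,
\[
\Theta=\prod_\lambda(1-\ell_\lambda p_\lambda z).
\]
By (iii) we have $p_\lambda zp_\lambda=0$, so each factor is invertible. Modulo $1-\lambda s$ we have $\Theta\equiv1-p_\lambda z$, and hence $p_\lambda\Theta\equiv p_\lambda(1-z)$. Therefore $b\in P$ if and only if $\Theta b\in(1-x)L$. Since $1-x$ is injective, $\Theta^{-1}(1-x)$ is an isomorphism $L\to P$.
\end{proof}

\subsection{Actions of finite groups on path algebras}
\begin{notation}
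Fix $n\geq2$, a primitive $n^{\rm th}$ root of unity $q$, and $G=\langle g\rangle$ of order $n$.
\begin{itemize}
\item $C$ is the cycle with vertices $i\in\ZZ/n\ZZ$ and arrows $t_i\colon i\to i-1$, and $t=\sum t_i$.
\item $Q$ is obtained from $C$ by adding a vertex $*$, a loop $s$ at $*$, and arrows $w_i\colon *\to i$.
\item $G$ acts on $\kk[s]$ and $\kk C$ by $g\cdot s=qs$, $\ g\cdot e_i=e_{i+1}$, $\ g\cdot t_i=t_{i+1}$.
\item $L$ is the algebra $\kk[s]\otimes\kk C$. Right $L$-modules are the same as $\kk[s]$-$\kk C$-bimodules.
\item $\sigma=\sum q^ie_i$, $\ x=s\sigma$ and $y=t$.
\end{itemize}
\end{notation}

Since $e_it=te_{i-1}$, we have $\sigma t=qt\sigma$ and $xy=qyx$. Both $x$ and $y$ are $G$-invariant. For fixed $i,j$, the group permutes the lines $\kk s^ie_kt^j$ simply transitively. So $L^G$ has basis $\{x^iy^j\}$, and $L^G=R$.

For $0\neq f\in y\kk[y^n]$, define a $G$-stable right ideal of $L$ and a $G$-algebra by
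\begin{equation}
P_f=\{b\in L\mid(1-f)b\in(1-x)L\},\qquad
B_f=\begin{pmatrix}\kk[s]&P_f\\0&\kk C\end{pmatrix}.
\end{equation}
Left multiplication by $1-x$ is injective and equivariant, so $P_f^G=I_f$.

\begin{theorem}\label{thm:cyclic}
\begin{enumerate}[(a)]
\item Each $B_f$ is isomorphic to $\kk Q$ as an algebra.
\item The resulting action of $G$ on $\kk Q$ is not linearizable.
\item The actions given by $f$ and $f'$ are conjugate if and only if $f'(y)=f(\mu y)$ for some $\mu\in\kk^\times$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) Apply Lemma \ref{lem:free} to left multiplication by $s$, $\sigma$ and $f$ on $L$. It gives $P_f\cong L$ as right $L$-modules. The triangular algebra with $L$ in place of $P_f$ is $\kk Q$, with $w_i$ corresponding to $e_i\in L$.

(b) The algebra $\kk[s]\times\kk C$ is semiprime, so $P_f$ is the largest nilpotent ideal of $B_f$. The two factors are indecomposable and nonisomorphic, so they are also determined by the algebra $B_f$. The vertices of $C$ correspond to the algebra maps $\kk C\to\kk$, and $G$ permutes these maps simply transitively.

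Suppose the action is filtered under some isomorphism $B_f\cong\kk Q$. The largest nilpotent ideal of $\kk Q$ meets $\kk Q_0\oplus\kk Q_1$ in $\bigoplus\kk w_i$, so this space is $G$-stable. By the previous paragraph, $G$ permutes the lines $\kk w_i$ simply transitively. Thus $\sum_jg^j\cdot w_0$ is an invariant free generator of the largest nilpotent ideal as a $\kk[s]$-$\kk C$-bimodule. Back in $B_f$, this says that $P_f$ is a free right $L$-module on an invariant element $w$. Taking invariants gives $I_f=wR$, contrary to Lemma \ref{lem:ideals}(a).

(c) Rescaling $t$ proves sufficiency. Conversely, an equivariant isomorphism $B_f\to B_{f'}$ induces equivariant automorphisms of $\kk[s]$ and $\kk C$, and so an equivariant automorphism $\theta$ of $L$. It also induces a $\theta$-semilinear equivariant bijection $P_f\to P_{f'}$. Hence $\theta(I_f)\cong I_{f'}$.

Equivariance forces $\theta(s)\in\kk^\times s$. Also $\theta$ preserves $t\,\kk C$, which is the commutator ideal of $\kk C$. So $\theta$ preserves $sL\cap R=xR$ and $tL\cap R=yR$. The units of $R$ are scalars, so $\theta$ rescales $x$ and $y$. Now apply Lemma \ref{lem:ideals}(b).
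\end{proof}

\begin{example}\label{eg:involution}
Let $n=2$ and $f=y$. Put $a=(1+s)/2$ and $b=(1-s)/2$. In Lemma \ref{lem:free} take $\Theta=(1-ae_0t)(1-be_1t)$, and use $w_i=\frac12\Theta^{-1}(1-x)e_i$ as arrows. Thus
\[
w_0=(b+b^2t)e_0,\qquad w_1=(a+a^2t+a^2bt^2)e_1.
\]
The resulting nonlinearizable involution of $\kk Q$ is given by $s\mapsto-s$, $\ e_0\leftrightarrow e_1$, $\ t_0\leftrightarrow t_1$, and
\begin{equation}\label{eq:involution}
\begin{split}
w_0&\mapsto w_1-ab\,w_1t^2+a^3w_0t^3,\\
w_1&\mapsto w_0+ab\,w_0t^2+a^2b^2w_0t^4-b^3w_1t^3.
\end{split}
\end{equation}
As a function of $at$ and $bt$, the coefficient matrix is that of one of Schwarz's $O(2)$-bundles, the one used in \cite{FM}.
\end{example}

\begin{corollary}\label{cor:allgroups}
Every nontrivial finite group $\Gamma$ has a faithful nonlinearizable action on the path algebra of a connected quiver.
\end{corollary}
\begin{proof}
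Choose a cyclic subgroup $G\neq1$, and let $B$ be the $\Gamma$-algebra coinduced from $B_f$. It is a product of $[\Gamma:G]$ copies of $\kk Q$, and $G$ acts on one factor as it does on $B_f$. The sum $e$ of the copies of $e_*$ is $\Gamma$-invariant. So $\Gamma$ acts faithfully on
\[
\hat B=\begin{pmatrix}\kk&eB\\0&B\end{pmatrix}.
\]
This is the path algebra of the connected quiver obtained by adding a vertex $\infty$ and an arrow from $\infty$ to each copy of $*$.

Arbitrarily long paths end at every vertex other than $\infty$. So $e_\infty\hat B$ is the sum of all one-dimensional left ideals, and every automorphism preserves it. A linearization of $\hat B$ therefore induces one of $B=\hat B/e_\infty\hat B$. This restricts to a linearization of the $G$-action on the factor $B_f$, which is impossible.
\end{proof}

\begin{remark}
The Hopf algebras $U_q(\mathfrak b)$, $U_q(\mathfrak{sl}_2)$ and $T(r,n)$ of \cite{KO} have nontrivial cyclic group algebras as quotients. So for each of them, the filtration assumption in \cite{KO} excludes families of conjugacy classes of actions with arbitrarily many parameters.
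\end{remark}

\subsection{Actions of semisimple Hopf algebras on free algebras}
We now pass to quivers with one vertex. A simple module $W$ takes over the role of the vertices of $C$.

\begin{theorem}\label{thm:free}
Let $H$ be a semisimple Hopf algebra, $W$ a simple module, and $U$ a finite-dimensional module in which $W$ does not occur. Suppose we are given:
\begin{enumerate}[(i)]
\item a one-dimensional submodule $\kk s\subset U$ and $\sigma\in\GL(W)$ such that $w\mapsto s\otimes\sigma w$ is $H$-linear;
\item a nonzero $H$-linear map $\tau\colon W\to W\otimes U$ with $(\sigma\otimes1)\tau=q\tau\sigma$ for some $q\neq1$.
\end{enumerate}
Then $H$ has a nonlinearizable action on the free algebra of rank $\dim U+\dim W$. Both $U$ and $W$ occur as submodules of this algebra.
\end{theorem}
\begin{proof}
The character of $\kk s$ has finite order, so a power of $\sigma$ is $H$-linear and hence scalar. Thus $\sigma$ is diagonalizable and $q$ is a root of unity.

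\emph{Construction.} Let $A=T(U)$, let $\cB$ be the category of equivariant $A$-bimodules, and let $L=A\otimes W\otimes A$. Define endomorphisms $x,y$ of $L$ in $\cB$ by
\[
x(1\otimes w\otimes1)=s\otimes\sigma w\otimes1,\qquad y(1\otimes w\otimes1)=1\otimes\tau(w).
\]
By (ii), $xy=qyx$. Set
\[
P=\{b\in L\mid(1-y)b\in(1-x)L\}\in\cB,\qquad B=T_A(P).
\]
Then $B$ is an $H$-module algebra. It contains $U$, and by \eqref{eq:elements} it contains the copy $(1-x)(1-qx)W$ of $W$.

Apply Lemma \ref{lem:free} to $y$ and to the two bimodule endomorphisms sending $1\otimes w\otimes1$ to $s\otimes w\otimes1$ and to $1\otimes\sigma w\otimes1$. It shows that $P\cong L$ as bimodules, without regard to $H$. So $B$ is a free algebra of the stated rank. Also, by \eqref{eq:unimodular} there is a split exact sequence in $\cB$
\begin{equation}\label{eq:split}
0\longrightarrow P\longrightarrow L\oplus L\xrightarrow{(1-x,\ 1-y)}L\longrightarrow0.
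\end{equation}

\emph{A test bimodule.} Since $W$ is simple and $H$ is semisimple, $\tau$ has an $H$-linear left inverse. Write it as a sum of $H$-linear maps $\pi_\mu$ with $\pi_\mu(\sigma\otimes1)=\mu\sigma\pi_\mu$. Each $\pi_\mu\tau$ is a scalar, and (ii) forces it to vanish unless $\mu=q$. So $\pi=\pi_q$ satisfies
\[
\pi\tau=1,\qquad \sigma^{-1}\pi=q\,\pi(\sigma^{-1}\otimes1).
\]
Choose an $H$-linear projection $u\mapsto\alpha(u)s$ of $U$ onto $\kk s$. Let $M=R\otimes W$, with $H$ acting on $W$ only, and define for $u\in U$
\[
u\cdot(r\otimes w)=\alpha(u)\,rx\otimes\sigma^{-1}w,\qquad
(r\otimes w)\cdot u=ry\otimes\pi(w\otimes u).
\]
The maps $U\otimes M\to M$ and $M\otimes U\to M$ are $H$-linear. The left and right actions commute because $xy=qyx$. So $M\in\cB$, and left multiplication by $R$ acts on $M$ by endomorphisms in $\cB$.

By Schur's lemma, $\Hom_\cB(L,M)=\Hom_H(W,M)$ is identified with $R$, where $r$ corresponds to $w\mapsto r\otimes w$. Precomposition with $x$ and $y$ becomes right multiplication by $x$ and $y$. So \eqref{eq:split} gives an isomorphism of left $R$-modules
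\[
\Hom_\cB(P,M)\cong R^2/R(1-x,\,1-y).
\]
The $R$-dual of this module is $\{(a,b)\mid(1-x)a+(1-y)b=0\}\cong I_y$. By Lemma \ref{lem:ideals}(a), the module $\Hom_\cB(P,M)$ is not free.

\emph{Derivations.} View $M$ as a $B$-bimodule on which $P$ acts by zero. Consider the left $R$-module $\Der_H(B,M)$ of $H$-linear derivations. A derivation $T_A(P)\to M$ is the same as a derivation $A\to M$ together with a bimodule map $P\to M$. An $H$-linear derivation $A\to M$ is zero, because $\Hom_H(U,M)=0$. So $\Der_H(B,M)\cong\Hom_\cB(P,M)$ is not free.

Suppose the action were filtered with respect to some free generating set $Z$ of $B$. Then $\bar Z=(\kk\oplus\kk Z)/\kk$ is a finite-dimensional $H$-module. Derivations $B\to M$ correspond to linear maps $\bar Z\to M$. By the Leibniz rule, a derivation is $H$-linear if and only if the corresponding map is. Hence
\[
\Der_H(B,M)\cong\Hom_H(\bar Z,M)\cong R\otimes\Hom_H(\bar Z,W)
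\]
is free, a contradiction.
\end{proof}

We may always enlarge $U$ so that it contains every simple module except $W$. All simple modules then occur in $B$, so $H$ acts faithfully.

\begin{corollary}\label{cor:hopf}
Let $H$ be semisimple, with a character $\chi\neq\varepsilon$ and a simple module $W$ such that $\chi\otimes W\cong W$. If $W$ does not occur in $W^*\otimes W$, then $H$ has a faithful nonlinearizable action on a free algebra of finite rank.
\end{corollary}
\begin{proof}
Let $\kk s$ afford $\chi$, and let $w\mapsto s\otimes\sigma w$ be an isomorphism. If $\sigma$ were scalar, the representation $\rho\colon H\to\End(W)$ would satisfy $\chi*\rho=\rho$. Since $\rho$ is convolution invertible, this would give $\chi=\varepsilon$. So $\sigma$ is not scalar, and $\dim W>1$.

Take $U=\kk s\oplus(W^*\otimes W)$. The operator $\tau\mapsto(\sigma\otimes1)\tau\sigma^{-1}$ on $\Hom_H(W,W\otimes U)$ has finite order. It does not fix the map $w\mapsto\sum w_i\otimes w_i^*\otimes w$ given by coevaluation, because $\sigma$ is not scalar. So it has an eigenvalue $q\neq1$, and Theorem \ref{thm:free} applies.
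\end{proof}

\begin{corollary}
Every nonabelian finite group which is nilpotent or has odd order has a faithful nonlinearizable action on a free algebra of finite rank.
\end{corollary}
\begin{proof}
The group is solvable, by the Feit--Thompson theorem in the second case. It suffices to find the data of Theorem \ref{thm:free} for a minimal nonabelian quotient. We use Notation \ref{not:groups}.

In case (i), take $U=\kk s\oplus\kk t$ and $\tau(w)=\sigma'w\otimes t$.

In case (ii), the group is not nilpotent, so it has odd order and $-1\notin D$. Since $1-d^{-1}=-d^{-1}(1-d)$, we can choose $d\neq1$ in $D$ with $1-d\notin D$. Then $V_d^*\not\cong W$. Let $\kk s$ afford a faithful character $\chi$ of the cyclic group $D$. Take
\[
U=\kk s\oplus V_d^*,\qquad \sigma w_c=\chi(c)w_c,\qquad \tau(w_c)=w_{dc}\otimes z_c.
\]
Here $q=\chi(d)\neq1$.
\end{proof}

\begin{example}\label{eg:dihedral}
For both nonabelian groups of order $8$, case (i) applies with $W$ faithful of dimension $2$, and the rank is $4$. For the dihedral group, the computation of Example \ref{eg:involution} gives the following two generators acting on $\kk\langle s,t,w_0,w_1\rangle$. The first sends $(s,t,w_0,w_1)$ to $(s,-t,w_0,-w_1)$. The second sends $(s,t)$ to $(-s,t)$ and acts on $w_0,w_1$ by \eqref{eq:involution}.
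\end{example}

\begin{example}
The Kac--Paljutkin Hopf algebra is generated by commuting grouplike involutions $g,h$ and an element $z$, with $zg=hz$, $\ zh=gz$, $\ z^2=\frac12(1+g+h-gh)$ and
\[
\Delta(z)=\tfrac12(1\otimes1+1\otimes g+h\otimes1-h\otimes g)(z\otimes z).
\]
Let $g$ and $h$ act on $U=\kk s$ by $-1$, and let $z$ act by $i=\sqrt{-1}$. On $W=\kk^2$ take
\[
g=-h=\begin{pmatrix}-1&0\\0&1\end{pmatrix},\quad
z=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\sigma=\begin{pmatrix}0&1\\i&0\end{pmatrix},\quad
\sigma'=\begin{pmatrix}0&1\\-i&0\end{pmatrix}.
\]
Then $z$ acts on $U\otimes W$ by the matrix $igz$ and on $W\otimes U$ by $-igz$. Both $\sigma$ and $\sigma'$ anticommute with $g$, and
\[
\sigma z=igz\sigma,\qquad \sigma'z=-igz\sigma',\qquad \sigma\sigma'=-\sigma'\sigma.
\]
So Theorem \ref{thm:free} applies with $\tau(w)=\sigma'w\otimes s$ and $q=-1$. It gives a nonlinearizable action on the free algebra of rank $3$. The action is faithful: $B$ has $T(W)$ as an equivariant quotient, and $W\otimes W$ contains all four characters.
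\end{example}

\section{Equivariant vector bundles and affine spaces}\label{sec:affine}
In this section $G$ is a reductive group, not necessarily connected, and $G$-modules are rational. A $G$-variety is \emph{linearizable} if it is equivariantly isomorphic to a finite-dimensional $G$-module. For a base module $V$ and a module $F$, we write $\triv F$ for the \emph{trivial} $G$-vector bundle $V\times F$. By the Quillen--Suslin theorem, the total space of any vector bundle over $V$ is an affine space.

\begin{theorem}\label{thm:serre}
The following are equivalent.
\begin{enumerate}[(a)]
\item $G$ is not abelian.
\item There is a nontrivial $G$-vector bundle over some $G$-module.
\item There is a $G$-vector bundle over some $G$-module on whose total space $G$ acts faithfully and nonlinearizably.
\end{enumerate}
\end{theorem}

Clearly (c) implies (b), and (b) implies (a) by \cite{MMP}. The rest of the section proves that (a) implies (c). As in \cite{Knop,MP}, our bundles are kernels of surjections between trivial bundles. Testing linearizability on the tangent bundle is also a known device; see \cite{Kraft}. What we add is a choice of surjection which is available for every group, and a first-order obstruction which detects it.

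\subsection{A trace obstruction}
\begin{lemma}\label{lem:trace}
Let $V,W,F$ be finite-dimensional modules, with $W$ simple and not occurring in $F$. Put $U=W^{\oplus k}\oplus F$. Let $M\colon V\to\GL(U)$ be an equivariant morphism with $M(0)=1$, and let $M_1\colon V\to\End(U)$ be its linear term. Then the sum $S\colon V\to\End(W)$ of the $k$ diagonal $W$-blocks of $M_1$ is zero.
\end{lemma}
\begin{proof}
Let $K\subset G$ be a maximal compact subgroup, let $g\in K$, and let $v\in V^g$. For $c\in\kk$, the operator $M(cv)$ commutes with $g$. Its determinant on each eigenspace of $g$ is a polynomial in $c$ without zeros, so it is constant. Thus $M_1(v)$ has trace zero on each eigenspace, and $\tr_U(gM_1(v))=0$.

Let $\pi\colon\End(W)\to V$ be any $G$-linear map. Then $v=\pi(g_W^{-1})$ is fixed by $g$. Integrating over $K$ and using the Schur orthogonality relations for matrix coefficients gives
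\[
0=\int_K\tr_U\bigl(g\,M_1(\pi(g_W^{-1}))\bigr)\,dg=\frac{1}{\dim W}\,\tr_{\End(W)}(S\circ\pi).
\]
By complete reducibility, the trace pairing of $\Hom_G(V,\End(W))$ with $\Hom_G(\End(W),V)$ is nondegenerate. So $S=0$.
\end{proof}

\subsection{Bundles from admissible pairs}
\begin{notation}\label{not:adm}
Let $W$ be a simple module and $V\subset\End(W)$ a simple submodule.
\begin{itemize}
\item $X$ is the endomorphism of $\triv W$ given by $X(v,w)=(v,vw)$.
\item $E=\kk[V]\otimes W$ is the module of sections of $\triv W$.
\item $E'\subset E$ is the $\kk[V]$-submodule generated by all simple $G$-submodules not isomorphic to $W$. Thus $E/E'$ is a sum of copies of $W$ as a $G$-module.
\item The pair $(W,V)$ is \emph{admissible} if $X^mE\subset E'$ for some $m\geq1$.
\item The pair is \emph{commutative} if $V\cong W$ and the evaluation map $V\otimes W\to W$ is symmetric under this identification.
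\end{itemize}
\end{notation}

The entries of $X$ are linear forms, so the pair is admissible whenever $E/E'$ is supported at the origin.

\begin{proposition}\label{prop:adm}
If $(W,V)$ is admissible and not commutative, then there is a $G$-vector bundle over $V$ whose total space is not linearizable.
\end{proposition}
\begin{proof}
The $\kk[V]$-module $E'$ is finitely generated. So it is the image on sections of an equivariant map $\Phi\colon\triv F\to\triv W$, where $W$ does not occur in $F$. By complete reducibility, $X^m=\Phi\Psi$ for an equivariant map $\Psi\colon\triv W\to\triv F$. Both $\Phi$ and $\Psi$ vanish at the origin, by Schur's lemma. The map
\[
\beta=(1-X,\ \Phi)\colon\triv W\oplus\triv F\longrightarrow\triv W
\]
has the equivariant section $\iota=(1+X+\dots+X^{m-1},\ \Psi)$. So $Y=\ker\beta$ is a $G$-vector bundle with fiber $F$ at the origin, and we have an isomorphism
\begin{equation}\label{eq:stable}
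(\beta,\ 1-\iota\beta)\colon\triv W\oplus\triv F\xrightarrow{\ \sim\ }\triv W\oplus Y
\end{equation}
which is the identity at the origin.

Suppose $\phi$ is an equivariant isomorphism from the total space of $Y$ to a $G$-module. The origin of $Y$ is a fixed point with tangent space $V\oplus F$. After a translation and a linear change, we may assume that $\phi$ maps to $V\oplus F$, that $\phi(0)=0$, and that $d\phi_0=1$. Along the zero section, the tangent bundle of $Y$ is $\triv V\oplus Y$. So $d\phi$ gives an isomorphism $\triv V\oplus Y\to\triv V\oplus\triv F$.

Combining it with \eqref{eq:stable} gives an equivariant automorphism $M$ of $\triv W\oplus\triv V\oplus\triv F$ with $M(0)=1$. Its diagonal block on $W$ is $1-X$. Its diagonal block on $V$ is the Jacobian matrix of the map $V\to V$ obtained by restricting $\phi$ to the zero section and projecting to $V$. The linear term of this Jacobian matrix is a symmetric bilinear map $\xi\colon V\times V\to V$.

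Now apply Lemma \ref{lem:trace}. If $V\not\cong W$, it gives $X=0$, which is false. If $V\cong W$, it gives $vw=\xi(v,w)$ for all $v,w$, so the pair is commutative. Both cases contradict the hypothesis.
\end{proof}

\subsection{Existence of admissible pairs}
\begin{lemma}\label{lem:exists}
There is an admissible pair which is not commutative in each of these cases:
\begin{enumerate}[(a)]
\item the identity component $G^0$ is not central in $G$;
\item $G$ is finite and not solvable;
\item $G=N\rtimes D$ is as in case (ii) of Section \ref{sec:groups}, and $G\not\cong S_3$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Choose a simple module $W$ on which $G^0$ does not act by scalars. The conjugates of a maximal torus generate $G^0$, so the torus has a nonzero weight on $\End(W)$. Let $\delta$ be such a weight of maximal length, for any Euclidean norm. Then $-\delta$ is also a weight of $\End(W)$. They cannot both be weights of $W$, since $2\delta$ is not a weight of $\End(W)$. So we may assume that $\delta$ is not a weight of $W$. Choose a simple submodule $V\subset\End(W)$ having the weight $\delta$. Then $V\not\cong W$.

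The module $E/E'$ has finitely many weights, so a linear form of weight $-\delta$ acts nilpotently on it. The linear forms acting nilpotently form a $G$-submodule of the simple module $V^*$. So all linear forms do, and $E/E'$ is supported at the origin.

(b) By Theorem \ref{thm:LMT}, there is a simple module $W$ with $\dim W>1$, no nonzero multiple of which is induced from a proper subgroup. The traceless endomorphisms of $W$ form a module without invariants, and its dimension is not divisible by $\dim W$. So it has a nontrivial simple submodule $V\not\cong W$.

Suppose $v\neq0$ lies in the support of $E/E'$. Its stabilizer $G_v$ is a proper subgroup. By the Chinese remainder theorem, $E/E'$ maps onto the direct sum of its fibers at the points of the orbit $Gv$. This sum is a nonzero multiple of $W$, and it is induced from $G_v$. This contradiction shows that $E/E'$ is supported at the origin.

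(c) Use Notation \ref{not:groups}. If $D=\{1,2\}$, then $2=-1$, so $\FF=\FF_3$ and $G\cong S_3$. We can therefore choose $d\in D$ with $d\neq1,2$. Put $V=V_d$, so that $Xw_c=z_cw_{dc}$. If $r$ is the order of $d$, then
\begin{equation}\label{eq:power}
X^{pr}w_c=\Bigl(\prod_{j=0}^{r-1}z_{d^jc}^{\,p}\Bigr)w_c.
\end{equation}
Since $\FF_p[d]$ is a field and $d\neq1$, the weights $(1-d)d^jc$ of these coordinates span $\FF_p[d]\,c$ over $\FF_p$. So some monomial $z$ in them, with all exponents less than $p$, has weight $-c$. Then $zw_c$ is $N$-invariant. As $W^N=0$, it lies in $E'$. The element \eqref{eq:power} is a multiple of $zw_c$, so the pair is admissible.

A vector of weight $\alpha$ in $V$ acts nontrivially on a vector of weight $\gamma$ in $W$ exactly when $\alpha=(d-1)\gamma$. For a commutative pair this relation would be symmetric in $\alpha$ and $\gamma$. That gives $(d-1)^2=1$, so $d=2$, contrary to our choice.
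\end{proof}

\subsection{Proof of Theorem \ref{thm:serre}}
The remaining groups are handled by the quantum plane.

\begin{lemma}\label{lem:classtwo}
If $G$ is nonabelian and $G/Z(G)$ is abelian, then there is a $G$-vector bundle over a two-dimensional module whose total space is not linearizable.
\end{lemma}
\begin{proof}
Use Notation \ref{not:groups}, and let $V=\kk\sigma\oplus\kk\sigma'$. Then $x=s\sigma$ and $y=t\sigma'$ are equivariant endomorphisms of $\triv W$ with $xy=qyx$. By Schur's lemma, the invariants in $s^it^j\otimes\End(W)$ are spanned by $x^iy^j$. So $\End_G(\triv W)=R$. By \eqref{eq:unimodular}, the kernel $Y$ of
\[
(1-x,\ 1-y)\colon\triv W\oplus\triv W\to\triv W
\]
is a $G$-vector bundle, and $\Hom_G(\triv W,Y)\cong I_y$ as right $R$-modules.

If the total space of $Y$ were linearizable, its tangent bundle would be equivariantly trivial. Restricting to the zero section and comparing fibers at the origin would give $\triv V\oplus Y\cong\triv V\oplus\triv W$. Now $\Hom_G(\triv W,\triv V)=0$, because $\kk[V]\otimes V$ is a sum of characters. So we would get $I_y\cong R$, contrary to Lemma \ref{lem:ideals}(a).
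\end{proof}

\begin{proof}[Proof that (a) implies (c)]
We first find a bundle $Y$ with nonlinearizable total space, without requiring faithfulness. For this we may replace $G$ by a quotient.

If $G^0$ is not central, use Lemma \ref{lem:exists}(a) and Proposition \ref{prop:adm}. Otherwise $G/Z(G)$ is finite. If it is abelian, use Lemma \ref{lem:classtwo}. If it is not, replace $G$ by a minimal nonabelian quotient of $G/Z(G)$. This finite group is nonsolvable, or falls under case (i) or (ii) of Section \ref{sec:groups}. So Lemmas \ref{lem:exists} and \ref{lem:classtwo} and Proposition \ref{prop:adm} apply, unless $G\cong S_3$. For $S_3$, Freudenburg and Moser-Jauslin \cite{FM} give a bundle of rank two over the two-dimensional simple module whose total space is not linearizable.

Return to the original group $G$, and let $J$ be the kernel of its action on $Y$. Choose a faithful $G$-module $U_0$ and put $U=U_0/U_0^J$. Since $J$ is reductive, it acts faithfully on $U$, and $U^J=0$. Then $Y\times U$ is a $G$-vector bundle over a $G$-module, and $G$ acts faithfully on it. If it were linearizable, so would be its fixed locus $(Y\times U)^J=Y$.
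\end{proof}

Every example above becomes linear after free generators are added, by \eqref{eq:unimodular} and \eqref{eq:stable}. We end with two problems that our methods leave open.

\begin{question}
Does some finite abelian group act nonlinearizably on a free associative algebra of finite rank?
\end{question}

\begin{question}
Let a semisimple Hopf algebra $H$ act on a free algebra $B$ of finite rank. Is there a finite-dimensional $H$-module $U$ such that the action on the free product $B*T(U)$ is linearizable?
\end{question}

\end{document}
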